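\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\T}{\mathscr{F}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\Gr}{\mathrm{Gr}^W}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\mm}{\mathfrak{m}}

\begin{document}

\title{Minimal models, motives and direct factors of quantum rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth minimal model, possibly relative to a base, and
let $X'$ be any smooth birational model over that base. The quantum
ring of $X$ over the base is shown to be a direct factor of that of
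$X'$. It follows that, in every dimension, the middle Hodge structures
of $X$ are direct summands of those of $X'$. In dimension at most seven
this holds in all degrees, so smooth minimal models minimize all Hodge
numbers. In dimension at most four it holds for rational Chow motives.

Two stronger statements fail in dimension four. The graph closure of a
$K$-equivalence can have a kernel on rational cohomology. An inequality
$X\le_K X'$ need not make the quantum ring of $X$ a factor of that of
$X'$, and need not give an embedding of derived categories.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

\subsection{Statement of main results}

Let $B$ be a complex projective variety, let $X$ and $X'$ be smooth
projective varieties of dimension $n$ with morphisms to $B$, and let
$f:X\dashrightarrow X'$ be a birational map over $B$. Consider the
condition
\begin{itemize}
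\item[$(*)$] $(K_X.C)\ge 0$ for every curve $C\subset X$ which maps to
a point of $B$.
\end{itemize}
Nothing is required of $X'$ or of the exceptional loci. If $B$ is a
point, $(*)$ says that $X$ is a minimal model. The condition also holds
when $X$ is a flop or a flip of $X'$ over $B$, and when $X\to B$ is a
crepant resolution.

Lee, Lin and Wang proved that for an ordinary flop the graph closure
$\T=[\bar\Gamma_f]$ identifies the Chow motives $\hat X$ and $\hat X'$,
and that for a simple ordinary flop it identifies the big quantum rings
after analytic continuation \cite[Theorems 0.1 and 0.2]{LLW}. For an
ordinary flip they showed that $\hat X$ is a direct summand of
$\hat X'$ \cite[\S2.3]{LLW}. We replace these special maps by an
arbitrary map satisfying $(*)$.

\begin{theorem}\label{t:motive}
Assume $(*)$.
\begin{enumerate}
\item The Hodge structure $H^k(X,\QQ)$ is isomorphic to a direct
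summand of $H^k(X',\QQ)$ if $|k-n|\le 1$, if $k\le 5$, or if
$k\ge 2n-5$. For $n\le 7$ this covers all $k$, and hence
\[
 h^{p,q}(X)\le h^{p,q}(X')\quad\text{for all }p,q.
\]
\item If $n\le 4$, then $\hat X$ is a direct summand of $\hat X'$ in
the category of Chow motives with rational coefficients.
\end{enumerate}
\end{theorem}

The middle degrees are reached through quantum cohomology. Write
$QH(X/B)$ for the big quantum ring, at its generic point, defined by
the curves contracted in $B$. For $B$ a point it is the usual big
quantum ring.

\begin{theorem}\label{t:quantum}
Assume $(*)$. Then $QH(X/B)$ is isomorphic to the local direct factor
of $QH(X'/B)$ containing the class of a point, after a finite chain of
extensions of scalars given by formal changes of variables.
\end{theorem}

The changes of variables are described in \S\ref{s:blowup}. Unlike the
identification in \cite{LLW}, they are not claimed to be linear or
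convergent. In this generality the graph closure itself cannot serve as
the identification.

\begin{theorem}\label{t:graph}
There are a $K$-equivalence $f:X\dashrightarrow X'$ of smooth
projective toric fourfolds and a surface $R\subset X$ with $\T[R]=0$.
In particular $\T$ is not injective on $H^4(X,\QQ)$.
\end{theorem}

Recall that $X\le_K X'$ means that $K_{Y/X}-K_{Y/X'}$ is effective on a
common resolution $Y$. Condition $(*)$ implies this inequality, and one
would like Theorem~\ref{t:quantum} to follow from the inequality alone.
It does not.

\begin{theorem}\label{t:order}
There are smooth projective fourfolds $X\le_K X'$ with the following
properties.
\begin{enumerate}
\item The even big quantum ring of $X$ has a direct factor of dimension
two, whereas every nonzero direct factor of that of $X'$ has dimension
at least three.
\item $D^b(X)$ contains an exceptional object and $D^b(X')$ does not.
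So there is no fully faithful exact functor $D^b(X)\to D^b(X')$.
\end{enumerate}
\end{theorem}

We do not know whether Theorem~\ref{t:motive}(1) holds in all degrees.
The first case left open is $H^6$ in dimension eight.

\subsection{Motivations}

\subsubsection*{Cohomology of minimal models}
Birational smooth minimal models are $K$-equivalent. They have the same
Betti numbers by Batyrev and Wang \cite{Ba,Wa1}, the same Hodge numbers
by Kontsevich's motivic integration, and isomorphic integral cohomology
groups \cite{SaSu}. Their Chow motives have been compared for
stratified Mukai flops \cite{FW} and for semismall flops \cite{Liu}. It
is natural to ask whether a minimal model also has the smallest
cohomology in its birational class (cf.\ \cite{Wa1}). Motivic
integration expresses the difference of two Betti numbers as a sum of
terms of both signs, and so does weak factorization.
Theorem~\ref{t:motive} determines the sign of the total.

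It was conjectured in \cite[\S4.3]{Wa2} that the graph closure of a
$K$-equivalence is an isomorphism on rational cohomology.
Theorem~\ref{t:graph} disproves this in the lowest possible dimension.

\subsubsection*{Decomposition of quantum rings}
The quantum invariance of \cite{LLW} was extended to all genera for
simple flops in \cite{ILLW}, and to all ordinary flops in genus zero in
\cite{LLQW}. McLean compared the small quantum products of birational
Calabi--Yau manifolds \cite{Mc}. When the canonical class drops, one
expects a decomposition. Iritani proved one for blow-ups \cite{Ir1},
and standard flips and simple GIT wall-crossings are treated in
\cite{ShSh,GYY}.

Our proof of Theorem~\ref{t:quantum} rests on Iritani's theorem. The
idea of following local factors through a weak factorization, and the
use of the fact that a nef canonical class allows only one factor, are
due to Katzarkov, Kontsevich, Pantev and Yu \cite{KKPY}. We add two
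observations. The point class singles out a factor which survives every
blow-down. And although that factor has no grading, the hard Lefschetz
theorem extracts from it an inequality in the middle degrees.

\subsubsection*{The DK hypothesis}
Kawamata conjectured that $K$-equivalent varieties are derived
equivalent, and that $X\le_K X'$ implies an embedding
$D^b(X)\to D^b(X')$ \cite[Conjecture 1.2]{Ka}.
Theorem~\ref{t:order}(2) disproves the second assertion. It has no
bearing on the first.

\subsection{Contents of the paper}
In \S\ref{s:1} we compare the exceptional loci of $f$ and $f^{-1}$. In
\S\ref{s:2} we treat the low degrees and the Chow motives, and prove
Theorem~\ref{t:graph}. In \S\ref{s:3} we prove Theorem~\ref{t:quantum}
and finish the proof of Theorem~\ref{t:motive}. The fourfolds of
Theorem~\ref{t:order} are constructed in \S\ref{s:4}.

\section{Minimal models}\label{s:1}

Assume $(*)$. Let $U\subset X$ be the largest open set which $f$ maps
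isomorphically onto an open subset of $X'$, and put $Z=X\setminus U$,
$Z'=X'\setminus U$. The divisorial components of $Z'$ are the prime
divisors of $X'$ which are exceptional over $X$. For a divisorial
valuation $v$ let $a_X(v)$ and $a_{X'}(v)$ be its discrepancies. They
are nonnegative integers. The following consequence of the negativity
lemma is well known.

\begin{lemma}\label{l:neg}
We have $a_X(v)\ge a_{X'}(v)$. The inequality is strict if the center
of $v$ on $X'$ lies in a divisorial component of $Z'$.
\end{lemma}

\begin{proof}
Take a common resolution $\phi:Y\to X$, $\phi':Y\to X'$ on which $v$ is
a divisor, and set $D=K_{Y/X}-K_{Y/X'}$. By $(*)$, $-D$ is $\phi'$-nef.
The divisor $D'=\phi'_*D=\phi'_*K_{Y/X}$ is effective, and its support
is the union of the divisorial components of $Z'$. The negativity lemma
\cite[Lemma 3.39]{KM}, applied to $D-\phi'^*D'$, gives
$D\ge\phi'^*D'$.
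\end{proof}

In particular every prime divisor of $X$ is a divisor on $X'$, so $Z$
has codimension at least two. Let $Z_1,\dots,Z_m$ be its components of
codimension two.

\begin{lemma}\label{l:comp}
There are distinct irreducible components $W_1,\dots,W_m$ of $Z'$, each
of codimension one or two in $X'$, such that $W_j$ is stably birational
to $Z_j$.
\end{lemma}

\begin{proof}
Let $v_j$ be the order of vanishing along $Z_j$, so that $a_X(v_j)=1$.
Let $W_j\subset Z'$ be its center on $X'$. If $a_{X'}(v_j)=0$, then
$W_j$ is a divisor. Otherwise $a_{X'}(v_j)=1$. On a smooth variety a
valuation of discrepancy one is the order of vanishing along a
subvariety of codimension two. By Lemma~\ref{l:neg} this subvariety
lies in no divisorial component of $Z'$, so it is itself a component.

In both cases $v_j$ is the order of vanishing along $W_j$. Hence the
$W_j$ are distinct, and the residue field of $v_j$ is purely
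transcendental over both $\CC(Z_j)$ and $\CC(W_j)$.
\end{proof}

\section{Correspondences and motives}\label{s:2}

In this section cohomology and Chow groups have rational coefficients,
and a tilde denotes a resolution of singularities.

\subsection{Low degrees}

\begin{proposition}\label{p:low}
Assume $(*)$. If $k\le5$ or $k\ge 2n-5$, then $H^k(X)$ is isomorphic to
a direct summand of $H^k(X')$.
\end{proposition}

\begin{proof}
By duality we may assume $k\le\min(5,n)$. The mixed Hodge structures
$H^k_Z(X)$ and $H^k_{Z'}(X')$ have weights at least $k$. Let $P^k$ and
$P'^k$ be their parts of weight $k$. The localization sequences give
exact sequences
\begin{equation}\label{e:loc}
\begin{gathered}
0\to \Gr_kH^{k-1}(U)\to P^k\to H^k(X)\to \Gr_kH^k(U)\to 0,\\
0\to \Gr_kH^{k-1}(U)\to P'^k\to H^k(X')\to \Gr_kH^k(U)\to 0.
\end{gathered}
\end{equation}
Polarizable Hodge structures form a semisimple category, so it suffices
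to show that $P^k$ is a subquotient of $P'^k$.

The space $P^k$ is spanned by Gysin images from resolutions of the
components of $Z$ \cite[\S8.2]{De}. Thus $P^k=0$ for $k\le3$. For
$k=4,5$ it is a quotient of $\bigoplus_jH^{k-4}(\tilde Z_j)(-2)$. Since
$H^0$ and $H^1$ are stable birational invariants, it remains to find an
injection
\[
 \gamma:\bigoplus\nolimits_jH^{k-4}(\tilde W_j)(-2)\longrightarrow P'^k,
 \qquad k=4,5.
\]
Fix an ample class $\eta$ on $X'$. If $W_j$ has codimension two, let
$\gamma(x_j)$ be the Gysin image of $x_j$. If $W_j$ is a divisor, let
it be the Gysin image of $\eta x_j$.

Suppose $\sum\gamma(x_j)=0$. Let $W_j^\circ\subset W_j$ be a smooth
dense open set which meets no other component of $Z'$. The restriction
$H^i(\tilde W_j)\to H^i(W_j^\circ)$ is injective for $i\le1$.
Restricting the relation to a neighborhood of $W_j^\circ$, we get
$x_j=0$ whenever $W_j$ has codimension two.

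Let $y\in P'^{k-2}$ be the sum of the Gysin images of the remaining
$x_j$. Its image in $H^{k-2}(X')$ is killed by $\eta$, hence vanishes
by hard Lefschetz, as $k-2<n$. Since $P^{k-2}=0$, the sequences
\eqref{e:loc} in degree $k-2$ show that $P'^{k-2}\to H^{k-2}(X')$ is
injective. So $y=0$. Restricting to each $W_j^\circ$ again gives
$x_j=0$.
\end{proof}

\subsection{Chow motives}

\begin{proof}[Proof of Theorem~\ref{t:motive}(2)]
The composition $\T^*\circ\T$ is represented by a cycle on
$\Delta_X\cup(Z\times Z)$ which equals the diagonal over $U$. If
$n\le3$, then $\dim (Z\times Z)<n$ and $\T^*\circ\T=\Delta_X$. If
$n=4$, then
\begin{equation}\label{e:TT}
 \T^*\circ\T=\Delta_X+\sum m_{ij}[Z_i\times Z_j]
\end{equation}
for some integers $m_{ij}$.

Let $n=4$, and let $a$ and $a'$ be the dimensions of the spaces of
algebraic classes in $H^4(X)$ and $H^4(X')$. These spaces have the same
image in $H^4(U)$. Put $e=\dim\Gr_4H^3(U)$. By \eqref{e:loc} the kernel
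of restriction to $U$ has dimension at most $m-e$ on $X$. On $X'$ it
has dimension at least $m-e$, since the image of $\gamma$ has dimension
$m$ and consists of algebraic classes. Hence $a\le a'$.

Homological and numerical equivalence agree in codimension two
\cite{Li}. Choose cycles $\alpha_1,\dots,\alpha_a\in A^2(X)$ forming a
basis modulo this equivalence, and let $\alpha_i^\vee$ be the dual
basis in their span. Then $p=\sum\alpha_i\times\alpha_i^\vee$ is a
symmetric projector, and $1-p$ sends $A^2(X)$ to numerically trivial
cycles. Define $p'$ on $X'$ in the same way. With $\mathbb L$ the
Lefschetz motive,
\[
 \hat X=(X,1-p)\oplus(\mathbb L^2)^{\oplus a},\qquad
 \hat X'=(X',1-p')\oplus(\mathbb L^2)^{\oplus a'}.
\]
Put $S=(1-p')\T(1-p)$. By \eqref{e:TT}, $S^*S=(1-p)+\nu$, where $\nu$
is a sum of products $\alpha\times\beta$ of numerically trivial cycles
in $A^2(X)$. Then $\nu^2=0$, so $S$ embeds $(X,1-p)$ as a direct
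summand of $(X',1-p')$. Together with $a\le a'$ this proves the claim.
\end{proof}

\subsection{The graph closure}

We have just seen that $\T^*\circ\T=\Delta_X$ if $n\le3$ and $Z$ has
codimension at least two. This applies to every $K$-equivalence in
dimension at most three, so the following example has minimal
dimension.

\begin{proof}[Proof of Theorem~\ref{t:graph}]
Place the points
\[
 a_{1,2}=(\pm1,0,0),\quad b_{1,2}=(0,\pm1,0),\quad
 c_{1,2}=(0,0,\pm1),\quad e=(1,0,2)
\]
at height one in $\mathbb R^4$, and use the lattice which they
generate. They satisfy
\[
 a_1+a_2=b_1+b_2=c_1+c_2,\qquad c_2+e=a_1+c_1,
\]
and $a_1,a_2,b_1,c_1$ is a basis. Their convex hull $\Pi$ is the
bipyramid with apexes $b_1,b_2$ over the trapezoid $a_2c_2a_1e$, and
$c_1$ is the midpoint of $a_2e$. Consider two triangulations of $\Pi$,
with tetrahedra
\[
\begin{array}{llll}
 \Sigma: & a_1a_2b_ic_j, & a_1b_ic_1e; & \\[2pt]
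 \Sigma': & a_2b_1b_2c_j, & b_1b_2c_je, & a_1b_ic_2e,
\end{array}
\qquad i,j\in\{1,2\}.
\]
By the relations, every tetrahedron is a lattice basis. The
triangulations agree on $\partial\Pi$. They are regular: on
$(a_1,a_2,b_1,b_2,c_1,c_2,e)$ take the heights $(0,0,1,1,1,1,3)$ for
$\Sigma$ and $(5,2,0,0,1,1,2)$ for $\Sigma'$.

Put $w=-c_1-c_2$, and let $\bar X$ be the projective toric variety
defined by the cones over the faces of the convex hull of $\Pi$ and
$w$. Let $o\in\bar X$ be the fixed point belonging to $\Pi$. The two
triangulations, together with the cones joining their common boundary
to $w$, define two projective modifications of $\bar X$. Their singular
cones all contain $w$. Resolve these by the same star subdivisions,
leaving the smooth cones unchanged \cite[Theorem 11.1.9]{CLS}. We
obtain smooth projective fourfolds $X$ and $X'$ which agree over
$\bar X\setminus\{o\}$ and are crepant over a neighborhood of $o$. They
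are therefore $K$-equivalent.

The edge $a_1c_1$ of $\Sigma$ is interior, so the toric divisors
$D_{a_1}$ and $D_{c_1}$ meet in a surface $R$ lying over $o$. On a
common toric resolution,
\[
 \T[R]=\phi'_*(\phi^*D_{a_1}.\phi^*D_{c_1}).
\]
This class is supported on the fiber of $X'$ over $o$. The surfaces in
that fiber correspond to the interior edges $b_1b_2$ and $c_2e$ of
$\Sigma'$. The coefficient of each is computed over its generic point.
It is the intersection number of $\phi^*D_{a_1}$ and $\phi^*D_{c_1}$ on
the toric surface obtained by subdividing the corresponding
two-dimensional cone along $\Sigma$.

The cone $\langle b_1,b_2\rangle$ is covered by the cones
$\langle a_1,a_2,b_i\rangle$. So $\phi^*D_{c_1}$ is zero on that
surface, and the coefficient vanishes. The cone $\langle c_2,e\rangle$
is subdivided by the rays
\[
 e,\qquad c_2+e=a_1+c_1,\qquad 2c_2+e=2a_1+a_2,\qquad c_2 .
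\]
The two inner rays give curves $G_1,G_2$ with $G_1^2=-2$ and
$(G_1.G_2)=1$. We have $\phi^*D_{a_1}=G_1+2G_2$ and
$\phi^*D_{c_1}=G_1$, so this coefficient is $-2+2=0$. Hence $\T[R]=0$.
Finally $[R]\ne0$ in $H^4(X)$ because $X$ is projective.
\end{proof}

\section{The principal factor of the quantum ring}\label{s:3}

\subsection{Quantum cohomology over a base}

Only finitely many smooth projective varieties will occur in each
argument. Let $G$ be either the group $\{\pm1\}$, acting on cohomology
by parity, or the Hodge group of the direct sum of their cohomologies.
In both cases $G$ is reductive, contains the parity operator and fixes
algebraic classes. It therefore preserves Gromov--Witten invariants.
The first choice suffices for statements about Betti numbers.

Let $Y$ be smooth and projective over $B$. Let $t=\sum t^iT_i$ be the
general element of $H^*(Y,\CC)^G$, where $T_0=1$. Define a product on
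the cohomology of $Y$ by
\[
 (a*b,c)=\sum_{\beta}\sum_{l\ge0}\frac{Q^\beta}{l!}
 \langle a,b,c,t,\dots,t\rangle_{0,l+3,\beta}.
\]
Here $\beta$ runs through the effective classes, modulo torsion, which
are contracted in $B$. The structure constants are homogeneous power
series in $Q$ and $t$, where
\[
 \deg Q^\beta=2(c_1(Y).\beta),\qquad \deg t^i=2-\deg T_i .
\]
Let $\KK_Y$ be an algebraic closure of the field generated by the
homogeneous series. Put
\[
 A_Y=QH(Y/B)=H^*(Y,\CC)^G\otimes\KK_Y,\qquad
 M_Y=H^*(Y,\CC)\otimes\KK_Y .
\]
Then $A_Y$ is a finite-dimensional commutative algebra. It acts on
$M_Y$, commuting with $G$.

Call $Y$ \emph{non-uniruled over $B$} if a very general point of $Y$
lies on no rational curve contracted in $B$. This property is invariant
under birational maps over $B$. It follows from $(*)$, since a rational
curve through a very general point is free and hence $K$-negative.

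Suppose that $Y$ has this property. For $\beta\neq0$ the evaluation
maps are not surjective, so all invariants with a point insertion
vanish. Therefore
\begin{equation}\label{e:pt}
 a*\pt=\chi(a)\,\pt ,
\end{equation}
where $\chi(a)$ is the component of $a$ in $H^0$. By associativity
$\chi:A_Y\to\KK_Y$ is a homomorphism. Its kernel $\mm_Y$ is spanned by
the classes of positive degree.

The localization $A_Y^0$ at $\mm_Y$ is the local direct factor
containing $\pt$. We call it the \emph{principal factor}, and write
$M_Y^0$ for the corresponding summand of $M_Y$. For an irreducible
complex representation $\rho$ of $G$, let $\mu_\rho$ denote the
multiplicity of $\rho$, and set
\[
 \kappa_\rho(Y)=\min_{a\in\mm_Y}\mu_\rho\big(\ker(a*:M_Y\to M_Y)\big).
\]
The components of $a$ in the other local factors may be taken to be
units. So $\kappa_\rho(Y)$ depends only on the pair $(A_Y^0,M_Y^0)$. It
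is the generic corank of a linear family of matrices, and is therefore
unchanged by extension of the ground field.

\subsection{Blow-ups}\label{s:blowup}

Let $\phi:Y\to V$ be the blow-up of a smooth projective variety along a
smooth connected center $W$ of codimension $r\ge2$, with exceptional
divisor $E$. In this subsection $Q$ denotes the Novikov variables of
$V$, and $t$ the parameters of $Y$. The Novikov monomial of a class
$\beta$ on $Y$ is identified with $Q^{\phi_*\beta}q^{-(E.\beta)}$. Put
\[
 \Lambda=\CC((q^{-1/s}))[[Q,t]],\qquad s=2(r-1).
\]

The quantum $D$-module $\mathrm{QDM}(Y)$ is the cohomology of $Y$,
with a further variable $z$ adjoined, equipped with the commuting
operators
\[
 \partial_{t^i}+z^{-1}T_i*,\qquad \delta_D+z^{-1}D* .
\]
Here $D$ is a divisor class, and $\delta_D$ multiplies the monomial of
$\beta$ by $(D.\beta)$. Note that $\delta_{-E}=q\partial_q$. We use
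Iritani's theorem in the following form.

\begin{theorem}[Iritani]\label{t:iritani}
There are $\tau\in H^*(V)\otimes\Lambda$ and
$\varsigma_1,\dots,\varsigma_{r-1}\in H^*(W)\otimes\Lambda$, and an
isomorphism of modules over $\CC[z]((q^{-1/s}))[[Q,t]]$
\[
 \Psi=(\Psi_V,\Psi_1,\dots,\Psi_{r-1}):\mathrm{QDM}(Y)\longrightarrow
 \tau^*\mathrm{QDM}(V)\oplus
 \bigoplus\nolimits_j\varsigma_j^*\mathrm{QDM}(W),
\]
with the following properties.
\begin{itemize}
\item[(a)] $\Psi$ commutes with the connections in the directions $t$,
$Q$ and $q$.
\item[(b)] The Jacobian of $(\tau,\varsigma_1,\dots,\varsigma_{r-1})$
with respect to $t$ is invertible.
\item[(c)] At $Q=t=0$ one has $\tau=O(q^{-1})$ and
$\Psi_V(\phi^*\alpha)=\alpha+O(q^{-1})$.
\item[(d)] The maps $\tau$, $\varsigma_j$ and $\Psi$ are
$G$-equivariant.
\end{itemize}
\end{theorem}

This is \cite[Theorems 1.1 and 5.18]{Ir1}. For (d) in the case of the
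Hodge group see \cite{Ir2,KKPY}. The Novikov variables of $W$ are
specialized to monomials in $Q$ and $q^{1/s}$ whose form will not
matter.

The theorem is stated in \cite{Ir1} for all parameters and all curve
classes. By (d) we may restrict to $G$-invariant parameters. If $V$
maps to $B$, we may also set $Q^d=0$ for the classes $d$ not contracted
in $B$, since these monomials span an ideal preserved by the
connections. We do both from now on.

The substitution $\tau$ is injective on the power series ring in $Q$
and the parameters of $V$. Indeed, by (b) the components of
$\theta=\tau-\tau|_{t=0}$ are part of a system of formal coordinates.
Put $\tau_\circ=\tau|_{Q=t=0}$. Let $g_dQ^d$ be a nonzero term of a
series $g$ whose degree against an ample class is least. After
substitution the coefficient of $Q^d$ is $g_d(\tau_\circ+\theta)$. By
(c) this equals $g_d(\theta)$ modulo negative powers of $q$, so it is
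nonzero. Consequently $\KK_Y$ and $\KK_V$ both embed in an algebraic
closure $\KK$ of the fraction field of $\Lambda$.

Setting $z=0$ in (a), we see that $\Psi|_{z=0}$ carries multiplication
by $T_i$ to multiplication by
$\partial_{t^i}(\tau,\varsigma_1,\dots,\varsigma_{r-1})$. With (b) this
gives an isomorphism of algebras
\begin{equation}\label{e:dec}
 A_Y\otimes\KK\;\cong\;(A_V\otimes\KK)\times
 \prod\nolimits_jA_W(\varsigma_j),
\end{equation}
where $A_W(\varsigma_j)$ is the quantum ring of $W$ specialized at
$\varsigma_j$. The map $\Psi|_{z=0}$ is a compatible $G$-isomorphism of
modules.

\subsection{Birational invariance}

\begin{lemma}\label{l:pt}
If $V$ is non-uniruled over $B$, then $\Psi_V(\pt)=\pt$.
\end{lemma}

\begin{proof}
We work over $\CC[z,z^{-1}]((q^{-1/s}))[[Q,t]]$. By \eqref{e:pt}, the
section $e^{-t^0/z}\pt$ of $\mathrm{QDM}(Y)$ is flat. So is the section
$e^{-\tau^0/z}\pt$ of $\tau^*\mathrm{QDM}(V)$, where $\tau^0$ is the
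component of $\tau$ in $H^0$. By (a),
\[
 \sigma=e^{-t^0/z}\Psi_V(\pt)-e^{-\tau^0/z}\pt
\]
is flat. We claim that $\sigma=0$.

Suppose not. Let $\omega$ be ample on $V$, and let $\sigma_dQ^d$ be a
nonzero term with $(\omega.d)$ least. Modulo $Q$ the quantum product of
$V$ is the cup product. Flatness along $\delta_\omega$ therefore gives
\[
 (\omega.d)\,\sigma_d+z^{-1}\omega\cup\sigma_d=0 .
\]
Since $\omega\cup$ is nilpotent, $d=0$. Flatness in the directions $t$
determines $\sigma_0$ from its value $\epsilon$ at $t=0$, so
$\epsilon\ne0$. By (c), $\epsilon$ contains only negative powers of
$q$. Flatness in the direction $q$ reads
\[
 q\partial_q\epsilon=-z^{-1}(q\partial_q\tau_\circ)\cup\epsilon .
\]
The highest power of $q$ in $\epsilon$ occurs on the left. It does not
occur on the right, because $\tau_\circ=O(q^{-1})$. This contradiction
proves the claim.

Thus $\Psi_V(\pt)=e^{(t^0-\tau^0)/z}\pt$. The left side has no negative
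powers of $z$, so $\tau^0=t^0$.
\end{proof}

\begin{proposition}\label{p:inv}
Let $Y_1$ and $Y_2$ be smooth, projective, non-uniruled over $B$, and
birational over $B$. Then $(A^0_{Y_1},M^0_{Y_1})$ and
$(A^0_{Y_2},M^0_{Y_2})$ are joined by a finite chain of isomorphisms,
each defined after extending scalars as in \S\ref{s:blowup}. In
particular
\[
 \dim A^0_{Y_1}=\dim A^0_{Y_2},\qquad
 \kappa_\rho(Y_1)=\kappa_\rho(Y_2).
\]
\end{proposition}

\begin{proof}
By weak factorization \cite[Theorem 0.1.1]{AKMW}, $Y_1$ and $Y_2$ are
joined by blow-ups and blow-downs of smooth projective varieties along
smooth centers. Each intermediate variety maps to $Y_1$ or to $Y_2$,
hence to $B$. So it is enough to treat one blow-up $Y\to V$.

Let $a\in A_Y\otimes\KK$ have component $a_V$ in the first factor of
\eqref{e:dec}. Apply $\Psi_V|_{z=0}$ to \eqref{e:pt}. By
Lemma~\ref{l:pt} we get $a_V*\pt=\chi(a)\pt$, that is,
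$\chi(a_V)=\chi(a)$. Hence \eqref{e:dec} matches the principal factor
of $Y$ with that of $V$, and $\Psi|_{z=0}$ matches their modules.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:quantum}]
Under $(*)$, every Novikov monomial of $X$ over $B$ has degree at most
zero. So does every parameter except $t^0$, on which the product does
not depend. Write $M_X^{\ge k}$ for the span of the classes of degree
at least $k$. Homogeneity gives
\begin{equation}\label{e:raise}
 \mm_X*M_X^{\ge k}\subset M_X^{\ge k+2}.
\end{equation}
So $\mm_X$ is nilpotent and $A_X=A_X^0$. Now apply
Proposition~\ref{p:inv} to $X$ and $X'$.
\end{proof}

\subsection{The middle degrees}

\begin{proof}[Proof of Theorem~\ref{t:motive}(1)]
By Proposition~\ref{p:low} and duality, it remains to treat $k=n$ and
$k=n+1$. Let $G$ be the Hodge group, and let $\rho$ be an irreducible
representation on which the parity operator acts by $(-1)^k$. It occurs
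only in degrees congruent to $k$ modulo two. We show that
\begin{equation}\label{e:sandwich}
 \mu_\rho(H^k(X))\;\le\;\kappa_\rho(X)=\kappa_\rho(X')\;\le\;
 \mu_\rho(H^k(X')).
\end{equation}

The equality is Proposition~\ref{p:inv}. By \eqref{e:raise}, every
$a\in\mm_X$ maps $M_X^{\ge k}$ to $M_X^{\ge k+2}$. The multiplicities
of $\rho$ in these two spaces differ by $\mu_\rho(H^k(X))$. This gives
the first inequality.

For the second, take for $a$ an ample class $\eta$ on $X'$. At $Q=t=0$
the operator $\eta*$ specializes to $\eta\cup$, and ranks cannot
increase under specialization. Hence
$\kappa_\rho(X')\le\mu_\rho(\ker\eta\cup)$. By hard Lefschetz,
$\eta\cup:H^i(X')\to H^{i+2}(X')$ is injective for $i<n$ and surjective
for $i\ge n$. Therefore
\[
 \mu_\rho(\ker\eta\cup)
 =\sum_{j\ge0}\Big(\mu_\rho(H^{k+2j}(X'))-\mu_\rho(H^{k+2j+2}(X'))\Big)
 =\mu_\rho(H^k(X')).
\]

Since $G$ is reductive and defined over $\QQ$, the inequalities
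\eqref{e:sandwich} give a $G$-equivariant split injection
$H^k(X,\QQ)\to H^k(X',\QQ)$. Both spaces have weight $k$, so it is a
morphism of Hodge structures.
\end{proof}

\section{The $K$-partial order}\label{s:4}

The example is obtained by performing an ordinary flip and then blowing
up a surface which contains the flipped curves. The blow-up raises the
canonical class by at least as much as the flip lowers it.

\subsection{The construction}

Let $\bar P\subset\PP^6$ be the projective cone over the Segre variety
$\PP^1\times\PP^2$. Its two small resolutions
\[
 P^-=\PP_{\PP^2}(\OO(-1)^{\oplus2}\oplus\OO)\dashrightarrow
 P=\PP_{\PP^1}(\OO(-1)^{\oplus3}\oplus\OO)
\]
form the local model of a simple ordinary flip \cite[\S2.3]{LLW}. The
flip replaces a plane by a line $\ell\subset P$. Let $h$ and $\xi$ be
the pull-backs to $P$ of the hyperplane classes of $\PP^1$ and $\PP^6$.
Both are base point free, $\xi$ is big, and $K_P=h-4\xi$. The line
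$\ell$ is cut out transversally by the fiber coordinates
$y_0,y_1,y_2$, which are sections of $\xi-h$.

Take a general hypersurface of degree $12$ in $\PP^6$. Let $X\to P^-$
and $X_0\to P$ be the double covers branched along its preimages. The
hypersurface misses the vertex of $\bar P$. So $X\dashrightarrow X_0$
flips two disjoint planes, with normal bundles $\OO(-1)^{\oplus2}$, to
two disjoint lines $\ell_1,\ell_2$. The class $K_{X_0}=2\xi+h$ is base
point free.

Choose general $f_i\in H^0(P,\xi+2h)$ and $g_i\in H^0(P,\xi+h)$, and
put
\[
 C_0=\Big\{\sum y_if_i=\sum y_ig_i=0\Big\}\subset P .
\]
Let $C\subset X_0$ be its preimage. By Bertini's theorem $C_0$ and $C$
are smooth surfaces away from the lines. They are smooth along the
lines as well: matrices of size $2\times3$ drop rank in codimension
two, so $(f_i;g_i)$ has rank two at every point of $\ell$. The surface
$C$ is a complete intersection of the nef and big classes $2\xi+h$ and
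$2\xi$. It is connected, by the Koszul resolution and Kawamata--Viehweg
vanishing. Let
\[
 \phi:X'=\mathrm{Bl}_CX_0\to X_0,
\]
with exceptional divisor $E$.

\begin{lemma}
We have $X\le_KX'$.
\end{lemma}

\begin{proof}
The blow-up of $X_0$ along $\ell_1\cup\ell_2$ is also the blow-up of
$X$ along the two planes. Its exceptional divisor $E_1$ has discrepancy
two over $X_0$ and one over $X$. On a common resolution $Y$, omitting
pull-backs, we get
\[
 K_{Y/X}-K_{Y/X'}=(K_{Y/X_0}-E_1)-(K_{Y/X_0}-E)=E-E_1 .
\]
Since $C$ contains both lines,
$\OO_Y(-E)=I_C\OO_Y\subset I_{\ell_1\cup\ell_2}\OO_Y=\OO_Y(-E_1)$.
Hence $E-E_1$ is effective.
\end{proof}

\begin{lemma}\label{l:even}
The class $K_C$ is nef and divisible by two. The integers $(C.C)$ and
$\chi(\OO_C)$ are even.
\end{lemma}

\begin{proof}
Adjunction gives $K_C=6\xi+2h$ and $K_{C_0}=2h$. Also
$(C.C)=(2\xi+h)^2(2\xi)^2$. Riemann--Roch on $C_0$ gives
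\[
 \chi(\OO_C)=\chi(\OO_{C_0})+\chi(\OO_{C_0}(-6\xi))
 =2\chi(\OO_{C_0})+6\big(\xi.(3\xi+h)\big)_{C_0}.\qedhere
\]
\end{proof}

\subsection{Quantum rings}

\begin{proof}[Proof of Theorem~\ref{t:order}(1)]
Take $B$ to be a point and $G=\{\pm1\}$. Since $X_0$ is minimal,
Theorem~\ref{t:quantum} gives
$\dim A_X^0=\dim H^{\mathrm{ev}}(X_0)$. On the other hand
$\dim A_X=\dim H^{\mathrm{ev}}(X_0)+2$, because two lines have been
replaced by planes. So the complement of the principal factor of $A_X$
has dimension two.

By \eqref{e:dec}, after extending scalars $A_{X'}$ is the product of
$A_{X_0}$ and a specialization of the quantum ring of $C$. Both
$K_{X_0}$ and $K_C$ are nef, so both factors are local by
\eqref{e:raise}. Their dimensions are $\dim H^{\mathrm{ev}}(X_0)\ge5$
and $\dim H^{\mathrm{ev}}(C)\ge3$.
\end{proof}

\begin{remark}
For every element of $A_{X'}$, all roots of the characteristic
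polynomial have multiplicity at least three. This is a Zariski closed
condition on the structure constants. It therefore persists under
specialization and analytic continuation, and neither can produce the
missing factor.
\end{remark}

\subsection{Derived categories}

\begin{proof}[Proof of Theorem~\ref{t:order}(2)]
The bundles $\OO(-1)$ and $\OO(-2)$ on $\PP^2$ are acyclic. Hence the
structure sheaf of either flipping plane is an exceptional object of
$D^b(X)$.

Suppose that $\mathscr E\in D^b(X')$ is exceptional. We first locate
its support, by an argument of Kawatani and Okawa \cite{KO}. Serre
duality gives
\[
 \mathrm{Hom}(\mathscr E,\mathscr E\otimes K_{X'})
 =\mathrm{Hom}(\mathscr E,\mathscr E[4])^\vee=0 .
\]
Thus every section of $K_{X'}$ acts by zero on $\mathscr E$, and
$\mathscr E$ vanishes wherever some section is nonzero. Since
$K_{X'}=\phi^*K_{X_0}+E$ and $K_{X_0}$ is base point free, $\mathscr E$
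is supported on $E$. We show that the Euler form $\chi(v,v)$ is even
for every class $v\in K(X')$ supported on $E$. This contradicts
$\chi(\mathscr E,\mathscr E)=1$.

Let $i:C\to X_0$, $j:E\to X'$ and $p:E\to C$ be the natural maps, let
$N=N_{C/X_0}$, and put $\Phi(b)=j_*(\OO_E(E)\otimes p^*b)$. The group
$K(E)$ is spanned by the classes $p^*a$ and $\OO_E(E)\otimes p^*b$. The
excess intersection formula \cite{Th} gives
\[
 \phi^*i_*a=j_*p^*a-\Phi(a\otimes\det N^\vee).
\]
Hence $v=\phi^*i_*a+\Phi(b)$ for some $a,b\in K(C)$.

The functors $\phi^*$ and $\Phi$ are fully faithful, and
$\chi(\phi^*w,\Phi(b))=0$ for all $w\in K(X_0)$ \cite{Or}. From
$j^!=\OO_E(E)\otimes j^*[-1]$ we get
$\chi(\Phi(b),\phi^*w)=-\chi_C(b,i^*w)$. The class
$i^*i_*a=a\cdot\lambda_{-1}(N^\vee)$ has Chern character
$\rk(a)\,c_2(N)$, and $\int_Cc_2(N)=(C.C)$. Therefore
\[
 \chi(v,v)=\rk(a)\big(\rk(a)-\rk(b)\big)(C.C)+\chi_C(b,b).
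\]
By Riemann--Roch on $C$,
\[
 \chi_C(b,b)=\rk(b)^2\chi(\OO_C)+(\rk(b)-1)\,c_1(b)^2-2\rk(b)\,c_2(b).
\]
Finally $c_1(b)^2\equiv(c_1(b).K_C)$ modulo two. By
Lemma~\ref{l:even}, every term is even.
\end{proof}

\end{document}
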